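\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{enumitem}
\usepackage{palatino}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\load}{\mathsf{load}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\pen}{\mathsf{pen}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}

\title{Clustering under Load Constraints:\\ Constant-Factor Approximations in Polynomial Time}
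\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Once the work given to each center is limited, clients can no longer be sent to their nearest centers. Bhore, Gadekar and Inamdar (2025) designed approximation schemes for many such assignment constraints, in structured metrics and in time exponential in the number $k$ of centers. Far less is known in polynomial time and general metrics, especially when the work that a client causes grows with its distance. The basic problem of this kind is \emph{Minimum-Load $k$-Clustering}: open $k$ centers and assign the clients so as to minimize the largest total connection cost of a center. It has been studied for over twenty years, and the best known approximation ratio was $O(k)$.

We give a deterministic polynomial-time $O(1)$-approximation for Minimum-Load $k$-Clustering in general metrics. It opens at most $k$ centers.

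The algorithm comes from a framework in which both the cost of a client and its consumption of a center's budget are arbitrary nondecreasing functions of distance. As consequences, we obtain constant factors for every monotone symmetric norm of the cluster costs in $k$-Median, $k$-Means and $(k,z)$-Clustering, and for $(k,z)$-Clustering under simultaneous bounds on size, load and radius, with a constant violation of these bounds. For minimizing the largest norm of a cluster, we obtain $O(1)$ for $\ell_z$ and top-$\ell$ norms and $O(\log n)$ for all monotone symmetric norms.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A clustering algorithm makes two decisions: where to open centers, and which center serves each client. In $k$-Median and $k$-Means the second decision is trivial, since every client goes to its nearest center. These \emph{Voronoi} problems are now well understood. The tight ratio $1+2/e+\varepsilon$ for $k$-Median was first reached in time fixed-parameter tractable (FPT) in $k$~\cite{CGKLL19}, and a recent preprint reaches it in polynomial time~\cite{OpenAI26}. When a center can take only a limited amount of work, the two decisions interact and the problem changes character.

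The best studied limit is a capacity, that is, a bound on the number of clients of a center. Capacitated $k$-Median has polynomial-time constant-factor algorithms that exceed either the capacities~\cite{BRU16,DL16,DL26} or the number of centers~\cite{Li17} by a factor $1+\varepsilon$. In FPT time it has a $(3+\varepsilon)$-approximation with no violation~\cite{CL19}. Bhore, Gadekar and Inamdar~\cite{BGI25} went beyond Voronoi assignments in a general way. Building on Abbasi et al.~\cite{ABB23}, they gave FPT approximation schemes for a wide family of assignment constraints in metrics of bounded scatter dimension. Their framework needs a coreset for the constraint, a structured metric, and time exponential in $k$. We study non-Voronoi clustering with none of the three.

\paragraph*{Load Constraints.}
A capacity charges every client the same amount. A depot that makes one trip per client is instead limited by the sum of the distances to its clients, which is called its \emph{load}. In \emph{Minimum-Load $k$-Clustering}, also known as minimum-load $k$-facility location and min-max star cover, the goal is to minimize the largest load. Any constant-factor solution of $k$-Median is an $O(k)$-approximation, and to our knowledge no better polynomial-time ratio was known for general metrics (see~\cite{HKS25}).

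All improvements relaxed the problem. Even et al.~\cite{EGKRS04} and Arkin, Hassin and Levin~\cite{AHL06} obtained constant factors with $O(k)$ centers. Gamlath and Grinberg~\cite{GG20} obtained $O(1/\varepsilon^2)$ with $(1+\varepsilon)k$ centers. Bandyapadhyay et al.~\cite{BFGPS22} obtained $3+\varepsilon$ in FPT time. Ahmadian et al.~\cite{ABFJSS18} gave an approximation scheme for the line and a quasi-polynomial one for trees. They also showed that natural local search fails and that even the configuration LP has a gap that grows almost linearly with $k$. They left the following question open.

\begin{question}\label{ques}
\emph{Does Minimum-Load $k$-Clustering have a polynomial-time constant-factor approximation in general metrics?}
\end{question}

We answer it affirmatively, as a special case of a theorem about all limits that depend monotonically on distance.

\subsection{Problem Formulation}

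The input consists of a set $P$ of $n\ge1$ clients, a finite set $F$ of facilities, a metric $d$ on $P\cup F$, and an integer $k\in[|F|]$. Distinct points may be at distance zero. A \emph{solution} $(X,f)$ is a set $X\subseteq F$ of at most $k$ \emph{centers} together with an assignment $f\colon P\to X$. Each facility can be opened only once. For $g\colon\R_{\ge0}\to\R_{\ge0}$ and $x\in X$, let
\[
\load_g(x)=\sum_{p\in f^{-1}(x)} g(d(p,x)).
\]
We write $\load_g(X,f)\in\R^k$ for the vector of these numbers, padded with zeros.

In \emph{Budgeted $k$-Clustering} we are also given two nondecreasing functions:
\begin{description}[leftmargin=*,itemsep=0pt]
\item[(i) a \emph{budget function} $\chi\ge0$.] A solution is \emph{feasible} if $\load_\chi(x)\le1$ for all $x\in X$.
\item[(ii) a \emph{cost function} $\varphi\ge0$.] We minimize a monotone symmetric norm of $\load_\varphi(X,f)$.
\end{description}
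Some special cases follow, where $z\ge1$ is a fixed integer.
\begin{itemize}[itemsep=0pt]
\item \textbf{Minimum-Load $k$-Clustering:} $\chi=0$, $\varphi(r)=r$, and the maximum norm.
\item \textbf{$(k,z)$-Clustering:} $\chi=0$, $\varphi(r)=r^z$, and the sum norm. The cases $z=1,2$ are $k$-Median and $k$-Means.
\item \textbf{Norms of cluster costs~\cite{HKS25}:} $\chi=0$, $\varphi(r)=r^z$, and any monotone symmetric norm, such as the total cost of the $\ell$ most expensive clusters.
\item \textbf{Capacity and load constraints:} $\chi(r)=1/U$ is a uniform capacity $U$, and $\chi(r)=r^z/B$ is a bound $B$ on the cost of every cluster.
\end{itemize}

\subsection{Capacities vs.\ Loads}\label{subsec:gap}

A constant violation of a capacity allows a center to absorb all clients of a neighboring center. No violation of a load bound has this effect, because the load of the moved clients grows with the distance they move.

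For an example, let $k$ be odd and take $k+1$ sites, each with one facility and $M\ge k$ clients. Group the sites into pairs. The two sites of a pair are at distance $1$, and different pairs are at distance $M$. Some site has no center, so the largest load is at least $M$. The natural LP opens every site to the extent $k/(k+1)$ and sends a $1/(k+1)$ fraction of each client to the other site of its pair. This is a load of $M/k$ per unit of opening. Thus the LP has gap $k$, and one additional center brings the optimum down to zero. All the difficulty of Question~\ref{ques} lies in removing the last few centers.

\subsection{Our Contributions}

\paragraph*{A Unified Framework for Budgeted Clustering.}
Let $\Top_\ell(v)$ be the sum of the $\ell$ largest entries of $v$. Throughout the paper,
\[
\alpha=52,\qquad \beta=10^5,\qquad \hat\varphi(r)=\varphi(r/\alpha),\qquad \hat\chi(r)=\chi(r/\alpha).
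\]
We have made no attempt to optimize the two constants.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given an instance of Budgeted $k$-Clustering, outputs a list of solutions with the following property. For every feasible solution $(O,f^*)$, the list contains a solution $(X,f)$ such that
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\load_{\hat\chi}(x)\le\beta$ for every $x\in X$, and
\item $\Top_\ell\bigl(\load_{\hat\varphi}(X,f)\bigr)\le\beta\cdot\Top_\ell\bigl(\load_\varphi(O,f^*)\bigr)$ for every $\ell\in[k]$.
\end{enumerate}
\end{theorem}

Every solution in the list has at most $k$ centers. The algorithm does not need to know the norm, since (b) gives the same bound for all monotone symmetric norms at once. Table~\ref{tab:results} lists the consequences, which are proved in Section~\ref{sec:applications}.

\begin{table}[t]
\centering
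\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Objective} & \textbf{Previous} & \textbf{This paper} & \textbf{Theorem}\\
\hline\hline
Largest load & $O(k)$ & $O(1)$ & \ref{thm:load}\\
\hline
Symmetric norm of $(k,z)$ cluster costs & $O(k)$ & $O(1)$ & \ref{thm:load}\\
\hline
Largest $\ell_z$ norm of a cluster & $O(k^{1/z})$ & $O(1)$ & \ref{thm:inner}\\
\hline
Largest top-$\ell$ norm of a cluster & $O(k)$ & $O(1)$ & \ref{thm:inner}\\
\hline
Largest symmetric norm of a cluster & $O(k)$ & $O(\log n)$ & \ref{thm:inner}\\
\hline
\end{tabular}
\caption{\small Polynomial-time ratios in general metrics with at most $k$ centers. The second column gives the best bounds known to us for the whole family in each row. They follow by solving a Voronoi problem, namely $(k,z)$-Clustering or minimum-norm clustering~\cite{CS19}.}
\label{tab:results}
\end{table}

\subsubsection{Approximations without Violation}

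For $\varphi(r)=r^z$, shrinking distances by $\alpha$ changes all loads by the factor $\alpha^z$. We therefore obtain true approximation algorithms, and in particular the answer to Question~\ref{ques}.

\begin{theorem}\label{thm:load}
Minimum-Load $k$-Clustering has a deterministic polynomial-time $O(1)$-approximation in general metrics. More generally, for every monotone symmetric norm of the cluster costs $\sum_{p\in f^{-1}(x)}d(p,x)^z$, there is such an algorithm with ratio $\alpha^z\beta$.
\end{theorem}

One may also measure a cluster by a norm of the distances of its clients~\cite{HKS25}.

\begin{theorem}\label{thm:inner}
Consider the problem of minimizing the largest norm of the distance vector of a cluster. It has a polynomial-time $O(1)$-approximation for every $\ell_z$ norm and every top-$\ell$ norm, with a constant independent of $z$ and $\ell$. It has a polynomial-time $O(\log n)$-approximation for every monotone symmetric norm.
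\end{theorem}

\subsubsection{Constrained $(k,z)$-Clustering}

\begin{theorem}\label{thm:constrained}
Consider $(k,z)$-Clustering in which every cluster must have at most $U$ clients, cost at most $B$ and radius at most $\rho$, where $U,B>0$. If a feasible solution exists, then in polynomial time we can find at most $k$ clusters, each with $O(U)$ clients, cost $O(B)$ and radius $O(\rho)$, whose total cost is within a constant factor of the optimum. The constants depend only on $z$.
\end{theorem}

\subsection{Technical Overview}

\subsubsection{Our Techniques}

We describe the ideas for Minimum-Load $k$-Clustering with target load $1$. Start from a fractional opening $y$ of $k$ facilities. Filtering divides the facilities into \emph{cells}, each of mass at least $1-\delta$ for a small constant $\delta$. Opening one center per cell, and more in cells of large mass, gives constant load. However, a cell of mass $1-\zeta$ overspends by $\zeta$. We must close enough cells to cancel the total overspending, net of what the heavier cells save.

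\vspace{.1cm}
\noindent\emph{\textbf{Asking the LP how to close a cell.}}
If an integral solution leaves a cell empty, the clients deep inside it must be spread over other cells. These clients are interchangeable, so the spreading is described by a flow. We add this flow to the LP, conditioned on the cell being empty. The constraints depend on the cells, and hence on $y$, so we generate them inside the ellipsoid method.

The conditional flow could rely on many facilities in one other cell, where we open only one. We therefore distinguish the first facility of each cell from its \emph{spare} facilities. Flow to first facilities can be imitated by our centers. A small amount of flow to spare facilities can be absorbed by one neighbor. If a cell sends a large amount to spare facilities, then their fractional mass pays for keeping that cell open.

\vspace{.1cm}
\noindent\emph{\textbf{Turning slack in the load into slack in the count.}}
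What remains is a packing problem in which no loss in the number of closed cells is allowed. Closing cells at random overloads a few centers, and cancelling those closings loses a constant fraction. But every cell is to be closed with probability only $O(\delta)$, so we can \emph{double} all probabilities. This doubles the expected load, which we can afford. After the cancellations, half of the doubled number of closings survives, and this is exactly enough. A closing need not be cancelled whenever one of its many receivers is overloaded. Since its clients are interchangeable, it is enough that half of its flow remains usable.

\vspace{.1cm}
\noindent\emph{\textbf{Handling all norms.}}
We guess the sorted optimal loads approximately and give every facility a \emph{type}, which is its allowed load. The number of facilities of each type is one more packing constraint, and it is treated like the load of a center.

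\subsubsection{Comparison to Earlier Work}

The first step gives a bicriteria guarantee of the kind proved by Gamlath and Grinberg~\cite{GG20}, and uses the filtering of Lin and Vitter~\cite{LV92}. Strengthening an LP on the regions where rounding fails is the approach of An, Singh and Svensson~\cite{ASS17}, Li~\cite{Li17}, and Demirci and Li~\cite{DL16} for capacities. The chain of siblings that defines our partners appears in~\cite{BFRS15}. Sampling followed by alteration is a standard tool for packing problems~\cite{BKNS12}. Guessing thresholds for a norm, and filtering before the final assignment, follow Chakrabarty and Swamy~\cite{CS19,CS19b}. The new ingredients are the conditional flow with its accounting of spare facilities, and the use of doubling to meet the bound $k$ exactly.

\section{Preliminaries}

We assume that $\varphi$, $\chi$ and the norm can be evaluated in polynomial time and that all numbers are rational. We use the standard dominance property of monotone symmetric norms (see~\cite{CS19}): if $v,w\in\R^k_{\ge0}$ and $\Top_\ell(v)\le\beta\,\Top_\ell(w)$ for all $\ell\in[k]$, then $\|v\|\le\beta\|w\|$.

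We need the rounding of Shmoys and Tardos in a form that serves all nondecreasing functions at once.

\begin{lemma}[\cite{ST93}]\label{lem:st}
Let $f\colon P\times X\to\R_{\ge0}$ satisfy $\sum_x f(p,x)=1$ for all $p$. In polynomial time we can find $f'\colon P\to X$ with $f(p,f'(p))>0$ for all $p$, and mark at most one client of each center as \emph{exceptional}, so that the following holds. For every $x\in X$ and every nondecreasing $g\ge0$, the sum of $g(d(p,x))$ over the other clients of $x$ is at most $\sum_p f(p,x)\,g(d(p,x))$.
\end{lemma}
\begin{proof}
For each $x$, order its fractional clients by decreasing distance and cut them into consecutive slots of mass $1$, the last of which may be smaller. This is a fractional matching of clients to slots that covers all clients, so its support contains an integral one. The client matched to the first slot of $x$ is exceptional. A client matched to a later slot is no farther from $x$ than any client of the preceding slot, and that slot has mass $1$.
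\end{proof}

\section{Framework}

\subsection{Formal Setup of the Framework}

We first solve the following problem, from which Theorem~\ref{thm:main} is derived in Section~\ref{subsec:mainproof}. In addition to $(P,F,d,k)$, a \emph{typed instance} has a finite set $\cT$ of types. Each type $t$ has an integer \emph{quota} $q_t\ge1$ and a nondecreasing \emph{usage function} $u_t\ge0$. A \emph{typed solution} is a solution together with a type for each center, such that at most $q_t$ centers have type $t$, and $\load_{u_t}(x)\le1$ for every center $x$ of type $t$.

\begin{definition}\label{def:relaxed}
Let $\Gamma=900$. A \emph{relaxed solution} is a set $X\subseteq F$ with $|X|\le k$ and numbers $f(p,x,t)\ge0$ with $\sum_{x\in X,\,t\in\cT}f(p,x,t)=1$ for every client $p$, such that, with $a(p,x,t)=u_t(d(p,x)/\alpha)$,
\begin{enumerate}[label=(R\arabic*),itemsep=0pt]
\item $a(p,x,t)\le1$ whenever $f(p,x,t)>0$;
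\item $\sum_{p,t}f(p,x,t)\,a(p,x,t)\le\Gamma$ for every $x\in X$;
\item $\sum_{p,x}f(p,x,t)\,a(p,x,t)\le\Gamma q_t$ for every $t\in\cT$.
\end{enumerate}
We call the product $f(p,x,t)\,a(p,x,t)$ the \emph{usage} of the triple $(p,x,t)$.
\end{definition}

\begin{theorem}\label{thm:typed}
There is a deterministic polynomial-time algorithm that returns a relaxed solution for every typed instance that has a typed solution.
\end{theorem}

Fix $\delta=1/48$ and $\gamma=2/\delta$.

\paragraph*{Fractional openings.}
The variable $y_{it}$ says that facility $i$ is opened with type $t$. Write $y_i=\sum_t y_{it}$ and $y(V)=\sum_{i\in V}y_i$. We require
\begin{equation}\label{eq:open}
y_{it}\ge0,\qquad y_i\le1,\qquad 1\le y(F)\le k,\qquad \sum_{i}y_{it}\le q_t .
\end{equation}

\paragraph*{Cells, cores and partners.}
Given such a $y$, let $R_p$ be the least radius such that the facilities within distance $R_p$ of client $p$ have mass at least $1-\delta$. Scan the clients in order of nondecreasing $R_p$. Add $p$ to a set $J$ of \emph{representatives} if $d(p,j)>2R_p$ for all $j$ already in $J$. The \emph{cell} $V_j$ consists of the facilities whose nearest representative is $j$, with ties broken arbitrarily.

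Suppose that $|J|\ge2$. For $j\in J$, let $\nu(j)$ be a nearest other representative and let $D_j=d(j,\nu(j))$. The \emph{core} of $j$ is
\[
G_j=\{p\in P: d(p,j)\le D_j/4\}.
\]
For each $l\in J$, list the representatives $j$ with $\nu(j)=l$ in order of nondecreasing $D_j$. The \emph{partner} $\pi(j)$ of the first one is $l$. The partner of each later one is its predecessor in the list.

\begin{observation}\label{obs:cells}
The following hold, where (c) and (d) assume $|J|\ge2$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Every client $p$ has a representative within distance $2R_p$. Distinct $j,l\in J$ satisfy $d(j,l)>2\max\{R_j,R_l\}$.
\item $V_j$ contains all facilities within distance $R_j$ of $j$. In particular, $y(V_j)\ge1-\delta$.
\item The cores are disjoint. If $p\in G_j$ and $i\in V_l$ with $l\ne j$, then $d(p,i)\ge d(j,l)/4\ge D_j/4$.
\item $\pi(j)\ne j$ and $d(j,\pi(j))\le2D_j$. Every representative is the partner of at most two others.
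\end{enumerate}
\end{observation}
\begin{proof}
Part (a) follows from the scan, and (b) follows from (a). A client in $G_j\cap G_l$ would give $d(j,l)\le d(j,l)/2$, contradicting (a). If $i\in V_l$, then $d(j,l)\le d(j,i)+d(i,l)\le2d(j,i)$, so $d(p,i)\ge d(j,l)/2-D_j/4\ge d(j,l)/4$. For (d), both $j$ and its predecessor are within distance $D_j$ of $\nu(j)$. A representative can be the partner only of the first entry of its own list and of its successor in the list that contains it.
\end{proof}

\paragraph*{The strengthened relaxation.}
For fixed $J$ and fixed cells, we define a linear system $\LP_J(y)$. Its first part is the natural relaxation, with variables $x_{pit}\ge0$:
\begin{equation}\label{eq:assign}
\sum_{i,t}x_{pit}=1,\qquad x_{pit}\le y_{it},\qquad \sum_p x_{pit}\,u_t(d(p,i))\le y_{it},
\end{equation}
where $x_{pit}=0$ whenever $u_t(d(p,i))>1$. If $|J|=1$, this is the whole system.

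Otherwise, a variable $e_j$ says that $V_j$ contains no center, and $s_j$ counts the spare centers of $V_j$:
\begin{equation}\label{eq:empty}
0\le e_j\le1,\qquad s_j=y(V_j)-1+e_j,\qquad s_j\ge0 .
\end{equation}
A \emph{route} of $j$ is a pair $(l,t)$ with $l\in(J\setminus\{j\})\cup\{*\}$ and $t\in\cT$. The symbol $*$ stands for all spare centers, and we put $d(j,*)=D_j$. The variable $g_{jlt}\ge0$ is the fraction of $G_j$ that takes route $(l,t)$ when $V_j$ is empty. We set $g_{jlt}=0$ whenever $u_t(d(j,l)/4)>1$, and abbreviate
\[
W_{jlt}=|G_j|\cdot u_t(d(j,l)/4)\cdot g_{jlt}.
\]
Terms with $l=j$ are read as zero. The remaining constraints are
\begin{align}
\sum_{l,t}g_{jlt}&=e_j && && (j\in J),\label{eq:flow}\\
\sum_{t}W_{jlt}&\le e_j, & \sum_{j',t}W_{j'lt}&\le1 && (j,l\in J),\label{eq:host}\\
\sum_{l}W_{jlt}&\le q_t\,e_j, & \sum_{j',l}W_{j'lt}&\le q_t && (j\in J,\ t\in\cT),\label{eq:type}\\
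\sum_{j,t}W_{j*t}&\le\sum_{j}s_j .\label{eq:spare}
\end{align}
The sums over $l$ in \eqref{eq:flow} and \eqref{eq:type} include $*$.

\begin{lemma}\label{lem:valid}
Let $J$ and the cells be built from any $y$ that satisfies \eqref{eq:open}. If $y^*$ is the indicator vector of a typed solution, then $\LP_J(y^*)$ is feasible.
\end{lemma}
\begin{proof}
The assignment of the typed solution satisfies \eqref{eq:assign}. Suppose that $|J|\ge2$. In every cell that contains a center, call one center \emph{first} and the others \emph{spare}. Let $e_j=1$ if $V_j$ contains no center, and $e_j=0$ otherwise. Then $s_j$ is the number of spare centers in $V_j$.

If $e_j=0$, put all $g_{jlt}=0$. If $e_j=1$, every client of $G_j$ is served in another cell. Give it the route $(l,t)$ if its center is the first center of $V_l$ and has type $t$, and the route $(*,t)$ if its center is spare and has type $t$. Let $g_{jlt}$ be the fraction of $G_j$ with route $(l,t)$. This gives \eqref{eq:flow}.

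By Observation~\ref{obs:cells}(c), a client with route $(l,t)$ contributes at least $u_t(d(j,l)/4)$ to the load of its center. So this number is at most $1$ if $g_{jlt}>0$, and $W_{jlt}$ is at most the total contribution of the clients of $G_j$ with that route. The cores are disjoint and every center has load at most $1$. Now \eqref{eq:host} holds because $V_l$ has at most one first center, \eqref{eq:type} because at most $q_t$ centers have type $t$, and \eqref{eq:spare} because there are $\sum_j s_j$ spare centers.
\end{proof}

\subsection{Algorithm}

Algorithm~\ref{algo:main} searches for an opening $y$ that is feasible for the system built from its own cells, and then rounds it in three steps.

\begin{algorithm}[h]
\caption{Computing a relaxed solution}\label{algo:main}
\begin{algorithmic}[1]
\State Run the ellipsoid method on the variables $y$.
\For{each point $y$ that it queries}
  \State \textbf{If} $y$ violates \eqref{eq:open} \textbf{then} use the violated inequality as a cut and continue.
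  \State Build $J$, the cells, the cores and the partners from $y$.
  \State \textbf{If} $\LP_J(y)$ is infeasible \textbf{then} use the cut of Lemma~\ref{lem:time} and continue.
  \State Open centers in all cells and compute the base assignment (Step 1).
  \State Select the set $S'$ of cells to close (Step 2).
  \State Close them, reassign their clients (Step 3), and \Return the result.
\EndFor
\State \Return $\bot$
\end{algorithmic}
\end{algorithm}

\paragraph*{Step 1: the base assignment.}
For $j\in J$, let $i_1,i_2,\dots$ be the facilities of $V_j$ in order of nondecreasing distance from $j$. Open the first $m_j=\lceil y(V_j)/4\rceil$ of them. They exist because $|V_j|\ge y(V_j)$. Write $c_j=i_1$, and note that $d(j,c_j)\le R_j$. Map each $i_r$ with $y_{i_r}>0$ to the center
\[
\sigma(i_r)=i_{\lceil(y_{i_1}+\dots+y_{i_r})/4\rceil}.
\]
For each client $p$, discard the values $x_{pit}$ with $d(p,i)<R_p$, and rescale the others to sum to $1$. Call the results $x'_{pit}$. The \emph{base assignment} sends the amount $x'_{pit}$ of $p$ to $\sigma(i)$ with type $t$.

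Let $\Delta=\sum_j m_j-k$ be the number of excess centers. If $\Delta\le0$, we take $S'=\emptyset$ and skip Step 2. This includes the case $|J|=1$, since then $m_j\le\lceil k/4\rceil\le k$.

\paragraph*{Step 2: selecting the cells to close.}
Put $\zeta_j=\min\{e_j,2\delta\}$ if $y(V_j)<2$, and $\zeta_j=0$ otherwise. The set of \emph{candidates} is
\[
\cC=\Bigl\{j\in J:\ \zeta_j>0\ \text{ and }\ \sum_t W_{j*t}\le\gamma e_j\Bigr\}.
\]
For a candidate $j$, let $\bar g_{jlt}=g_{jlt}/e_j$ and $\bar W_{jlt}=W_{jlt}/e_j$. By \eqref{eq:flow}, $\bar g_j$ is a probability distribution on the routes of $j$. For $S\subseteq\cC$ define
\[
H_{jl}(S)=\sum_{j'\in S\setminus\{j\}}\sum_t\bar W_{j'lt}\quad(l\in J),
\qquad
Q_{jt}(S)=\frac1{q_t}\sum_{j'\in S\setminus\{j\}}\sum_l\bar W_{j'lt}.
\]
These measure how heavily the other members of $S$ use the cell $V_l$ and the type $t$. The \emph{congestion} of a route of $j$ is
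\[
b_{jlt}(S)=
\begin{cases}
\ind[l\in S]+H_{jl}(S)/32+Q_{jt}(S)/32 & \text{if } l\in J,\\
Q_{jt}(S)/32 & \text{if } l=*.
\end{cases}
\]
Finally, let
\[
\pen_j(S)=\ind[\pi(j)\in S]+2\sum_{l,t}\bar g_{jlt}\,b_{jlt}(S),
\qquad
\Psi(S)=\sum_{j\in S}\bigl(1-\pen_j(S)\bigr).
\]
Lemma~\ref{lem:select} finds a set $S$ with $\Psi(S)\ge\Delta$. We take $S'=\{j\in S:\pen_j(S)<1\}$.

\paragraph*{Step 3: closing the cells.}
Every $j\in S'$ has $y(V_j)<2$, so $c_j$ is the only center in its cell. Close $c_j$ for all $j\in S'$, and change the base assignment as follows.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Let $p\in G_j$ with $j\in S'$. Delete the whole base assignment of $p$. Call a route of $j$ \emph{good} if its congestion is less than $1$. Distribute $p$ over the good routes in proportion to $\bar g_{jlt}$. A route $(l,t)$ with $l\in J$ leads to $c_l$, and a route $(*,t)$ leads to $c_{\pi(j)}$, in both cases with type $t$.
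\item Move every remaining amount assigned to a closed center $c_j$ to $c_{\pi(j)}$, keeping its type.
\end{enumerate}

\subsection{Analysis}

\subsubsection{Running time}

\begin{lemma}\label{lem:time}
If a typed solution exists, then Algorithm~\ref{algo:main} reaches, in polynomial time, a point $y$ that satisfies \eqref{eq:open} and for which $\LP_J(y)$ is feasible.
\end{lemma}
\begin{proof}
Let $\cY$ be the convex hull of the indicator vectors of typed solutions. It is a nonempty $0/1$ polytope, and it satisfies \eqref{eq:open}. For fixed $J$ and cells, the system $\LP_J(y)$ has polynomial size and the form $Av\le b+By$, where $A$, $b$ and $B$ do not depend on $y$. If it is infeasible at the queried point, Farkas' lemma gives $\lambda\ge0$ with $\lambda^{\top}A=0$ and $\lambda^{\top}(b+By)<0$. We can find an extreme such $\lambda$, whose encoding length is polynomial in the size of the instance. By Lemma~\ref{lem:valid}, the inequality $\lambda^{\top}(b+By')\ge0$ holds for all $y'\in\cY$, and we use it as the cut.

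Until the algorithm stops, it therefore answers as a separation oracle for $\cY$. With a separation oracle, the ellipsoid method finds a point of a nonempty $0/1$ polytope in polynomial time~\cite[Chapter~6]{GLS88}. No point of $\cY$ can be cut, so the algorithm stops at that point or earlier.
\end{proof}

Steps 1 and 3 clearly take polynomial time. Step 2 does so by Lemma~\ref{lem:select}.

\subsubsection{Correctness}

Fix the point $y$ at which the algorithm stops, and a solution of $\LP_J(y)$. We first analyze the base assignment. We then show that there are enough candidates, and that enough of them can be closed together.

\begin{lemma}\label{lem:base}
We have $x'_{pit}\le x_{pit}/\delta$. If $x'_{pit}>0$ and $i\in V_j$, then $d(p,j)\le4d(p,i)$ and $d(p,\sigma(i))\le7d(p,i)$. The facilities mapped to any one center have total mass at most $5$.
\end{lemma}
\begin{proof}
The facilities at distance less than $R_p$ from $p$ have mass less than $1-\delta$. Since $x_{pit}\le y_{it}$, more than $\delta$ of the assignment of $p$ is kept. This gives the first claim.

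If $x'_{pit}>0$, then $R_p\le d(p,i)$. Some representative is within distance $2R_p$ of $p$, and $j$ is the representative nearest to $i$. Hence $d(i,j)\le3d(p,i)$ and $d(p,j)\le4d(p,i)$. Since every $y_i$ is at most $1$, the index of $\sigma(i_r)$ is at most $r$. Thus $d(j,\sigma(i))\le d(j,i)$, which gives $d(p,\sigma(i))\le7d(p,i)$.

The facilities mapped to one center are consecutive among those of positive mass, and their prefix sums lie in an interval of length $4$. The first of them has mass at most $1$, so their total mass is at most $5$.
\end{proof}

In the next two lemmas we assume $\Delta>0$, so that $|J|\ge2$.

\begin{lemma}\label{lem:enough}
$\sum_{j\in\cC}\zeta_j\ge\Delta$.
\end{lemma}
\begin{proof}
We claim that every $j\in J$ satisfies
\begin{equation}\label{eq:account}
m_j-y(V_j)\le\zeta_j-s_j/\gamma .
\end{equation}
Note that $0\le s_j\le y(V_j)$ by \eqref{eq:empty}. There are three cases.
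\begin{itemize}[itemsep=0pt]
\item If $y(V_j)\ge2$, then $m_j\le y(V_j)/2$. The left side is at most $-y(V_j)/2\le-s_j/\gamma$.
\item If $y(V_j)<2$ and $e_j\le2\delta$, then $m_j=1$ and $\zeta_j=e_j$. The left side equals $\zeta_j-s_j$.
\item If $y(V_j)<2$ and $e_j>2\delta$, then $m_j=1$ and $\zeta_j=2\delta$. The left side is at most $\delta$ by Observation~\ref{obs:cells}(b). The right side is at least $2\delta-2/\gamma=\delta$.
\end{itemize}
Summing \eqref{eq:account} and using $y(F)\le k$ gives
\[
\Delta\le\sum_{j\in J}\zeta_j-\frac1\gamma\sum_{j\in J}s_j .
\]
Every $j\notin\cC$ satisfies $\zeta_j\le\frac1\gamma\sum_tW_{j*t}$, because either $\zeta_j=0$ or $\gamma\zeta_j\le\gamma e_j<\sum_tW_{j*t}$. By \eqref{eq:spare}, these $j$ contribute at most $\frac1\gamma\sum_js_j$ to the first sum. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:select}
A set $S\subseteq\cC$ with $\Psi(S)\ge\Delta$ can be found deterministically in polynomial time.
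\end{lemma}
\begin{proof}
Put each $j\in\cC$ into $S$ independently with probability $2\zeta_j$. This probability is at most $4\delta=1/12$, and it is also at most $2e_j$. The second inequalities of \eqref{eq:host} and \eqref{eq:type} give
\[
\E[H_{jl}(S)]\le2\sum_{j',t}W_{j'lt}\le2,
\qquad
\E[Q_{jt}(S)]\le\frac2{q_t}\sum_{j',l}W_{j'lt}\le2 .
\]
Hence $\E[b_{jlt}(S)]\le\frac1{12}+\frac1{16}+\frac1{16}=\frac5{24}$, and
\[
\E[\pen_j(S)]\le\frac1{12}+2\cdot\frac5{24}=\frac12 .
\]
The value $\pen_j(S)$ does not depend on whether $j\in S$. By independence and Lemma~\ref{lem:enough},
\[
\E[\Psi(S)]=\sum_{j\in\cC}2\zeta_j\bigl(1-\E[\pen_j(S)]\bigr)\ge\sum_{j\in\cC}\zeta_j\ge\Delta .
\]
The function $\Psi$ is an explicit multilinear polynomial of degree two in the indicators of $S$. We can thus fix the indicators one at a time without decreasing the conditional expectation.
\end{proof}

\paragraph*{Proof of Theorem~\ref{thm:typed}.}
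We check that the output is a relaxed solution.

\emph{Number of centers.} If $\Delta\le0$, there is nothing to prove. Otherwise, every term of $\Psi(S)$ is at most $1$, and the terms with $j\notin S'$ are not positive. So $|S'|\ge\Psi(S)\ge\Delta$, and at most $k$ centers remain.

\emph{The assignment is well defined.} Let $j\in S'$. Since $\pen_j(S)<1$, we have $\pi(j)\notin S$ and $\sum_{l,t}\bar g_{jlt}b_{jlt}(S)<1/2$. By Markov's inequality, the good routes carry more than half of $\bar g_j$. Hence a client of $G_j$ sends at most $2\bar g_{jlt}$ along a good route $(l,t)$. A good route with $l\in J$ has $l\notin S$. All amounts therefore go to centers that stay open.

\emph{Distances.} For $l\in J\setminus\{j\}$, Observation~\ref{obs:cells}(a) gives $d(j,c_l)\le d(j,l)+R_l\le\frac32d(j,l)$. In particular, $d(j,c_{\pi(j)})\le3D_j$. There are four kinds of amounts in the final assignment.
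\begin{itemize}[itemsep=0pt]
\item An unmoved base amount $x'_{pit}$ travels at most $7d(p,i)$ by Lemma~\ref{lem:base}.
\item A base amount $x'_{pit}$ moved from $c_j$ in (ii) has $p\notin G_j$, so $D_j<4d(p,j)$. It travels at most $d(p,j)+3D_j\le13\,d(p,j)\le52\,d(p,i)$.
\item A client of $G_j$ on a route $(l,t)$ with $l\in J$ travels at most $D_j/4+\frac32d(j,l)\le7\cdot d(j,l)/4$.
\item A client of $G_j$ on a route $(*,t)$ travels at most $D_j/4+3D_j=13\cdot d(j,*)/4$.
\end{itemize}
Since $\alpha=52$, the value $a(p,x,t)$ is at most $u_t(d(p,i))$ for the first two kinds and at most $u_t(d(j,l)/4)$ for the last two. These are at most $1$ on the supports of $x$ and $g$, which proves (R1). Moreover, by \eqref{eq:assign} and Lemma~\ref{lem:base}, the base amounts that come from a pair $(i,t)$ have total usage at most $y_{it}/\delta$. A good route $(l,t)$ of $j\in S'$ has total usage at most $2\bar W_{jlt}$.

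\emph{Usage of a center.} The unmoved base amounts at a center have usage at most $5/\delta$. A center $c_l$ can receive three further contributions.
\begin{itemize}[itemsep=0pt]
\item At most two closed representatives $j$ have partner $l$. Each moves base amounts of usage at most $y(V_j)/\delta\le2/\delta$ to $c_l$.
\item The routes $(*,t)$ of each of these $j$ have usage at most $2\sum_t\bar W_{j*t}\le2\gamma=4/\delta$, because $j\in\cC$.
\item Suppose that some $j\in S'$ has a good route $(l,t)$. Then $H_{jl}(S)<32$, and $\sum_{t'}\bar W_{jlt'}\le1$ by \eqref{eq:host}. Hence all routes to $l$, over all members of $S'$, have usage at most $2\cdot33=66$.
\end{itemize}
The total is at most $5/\delta+2(2/\delta+4/\delta)+66=882\le\Gamma$. This proves (R2).

\emph{Usage of a type.} The base amounts of type $t$ have usage at most $q_t/\delta=48q_t$ by \eqref{eq:open}. Suppose that some $j\in S'$ has a good route of type $t$. Then $Q_{jt}(S)<32$, and $\sum_l\bar W_{jlt}\le q_t$ by \eqref{eq:type}. Hence all routes of type $t$ have usage at most $66q_t$. The total is at most $114q_t$, which proves (R3). \hfill$\square$

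\subsection{From Relaxed Solutions to Clusterings}\label{subsec:mainproof}

\paragraph*{Proof of Theorem~\ref{thm:main}.}
Fix a feasible solution $(O,f^*)$, and let $L_1\ge\dots\ge L_k$ be the entries of $L=\load_\varphi(O,f^*)$. Assume first that $L_1>0$.

\emph{Guessing the types.} Let $\cT=\{0,1,\dots,\lfloor\log_2k\rfloor\}$. Let $\theta_t$ be the least power of two that is at least $\max\{L_{2^t},L_1/k\}$. For some client $p$ and facility $i$, the value $L_1$ lies between $\varphi(d(p,i))$ and $n\,\varphi(d(p,i))$. So there are polynomially many possibilities for $\theta_0$. The $\theta_t$ form a nonincreasing sequence of at most $\log_2k+1$ powers of two in $[\theta_0/(2k),\theta_0]$, and there are $O(k^2)$ such sequences. The algorithm tries all of them and adds to its list every solution that it obtains. Consider the correct guess.

For $\ell\in[k]$, put $\Theta_\ell=\sum_{r=1}^{\ell}\theta_{\lfloor\log_2r\rfloor}$. Since $2^{\lfloor\log_2r\rfloor}\ge\lceil r/2\rceil$,
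\begin{equation}\label{eq:theta}
\Theta_\ell\le\sum_{r=1}^{\ell}\Bigl(2L_{\lceil r/2\rceil}+\frac{2L_1}{k}\Bigr)\le6\,\Top_\ell(L).
\end{equation}
With $\tau=\lfloor\log_2\ell\rfloor$, we also have
\begin{equation}\label{eq:tau}
\sum_{t<\tau}2^t\theta_t\le\Theta_\ell
\qquad\text{and}\qquad
\ell\,\theta_\tau\le\Theta_\ell .
\end{equation}

\emph{The typed instance.} Put $q_t=2^t$ and
\[
u_t(r)=\frac12\Bigl(\frac{\varphi(r)}{\theta_t}+\chi(r)\Bigr).
\]
Giving type $\lfloor\log_2r\rfloor$ to the center of $O$ with the $r$-th largest load turns $(O,f^*)$ into a typed solution. Theorem~\ref{thm:typed} returns a relaxed solution $(X,f)$. For every triple $(p,x,t)$,
\[
\hat\varphi(d(p,x))\le2\theta_t\,a(p,x,t)
\qquad\text{and}\qquad
\hat\chi(d(p,x))\le2\,a(p,x,t).
\]

Consider any set of at most $\ell$ centers. We bound their total fractional $\hat\varphi$-load by using (R3) for the types $t<\tau$ and (R2) for the other types. By \eqref{eq:tau}, it is at most
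\[
2\Gamma\sum_{t<\tau}2^t\theta_t+2\Gamma\ell\,\theta_\tau\le4\Gamma\,\Theta_\ell .
\]
Next, let $C_p=\sum_{x,t}f(p,x,t)\,\hat\varphi(d(p,x))$, and consider any set of at most $\ell$ clients. Using (R3) for $t<\tau$ and (R1) for the other types, their values $C_p$ sum to at most
\[
2\Gamma\sum_{t<\tau}2^t\theta_t+2\ell\,\theta_\tau\le2(\Gamma+1)\,\Theta_\ell .
\]

\emph{Rounding.} Forget the types. For each client, keep the half of its unit mass that is assigned to its nearest centers, and double it. Fractional loads at most double. The discarded half was at least as far away as the kept half, so every center $x$ that still serves $p$ has $\hat\varphi(d(p,x))\le2C_p$. Now apply Lemma~\ref{lem:st}. Different centers have different exceptional clients. Hence any $\ell$ centers have total $\hat\varphi$-load at most
\[
8\Gamma\,\Theta_\ell+4(\Gamma+1)\,\Theta_\ell=10804\,\Theta_\ell .
\]
By \eqref{eq:theta}, this is at most $\beta\,\Top_\ell(L)$, which proves (b). By (R2) and (R1), every center has $\hat\chi$-load at most $4\Gamma+2\le\beta$, which proves (a).

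Finally, to cover the case $L_1=0$, the algorithm makes one more guess. All $\theta_t$ equal a number $\theta>0$ such that $10804\,\theta$ is smaller than every positive value $\hat\varphi(d(p,i))$. The argument above gives (a) and bounds every $\hat\varphi$-load by $10804\,\theta$. So all these loads are zero. \hfill$\square$

\section{Applications of the Framework}\label{sec:applications}

In each application we run the algorithm of Theorem~\ref{thm:main}, discard the solutions that violate (a), and return the best remaining one.

\subsection{Objectives Defined by Cluster Costs}

\subsubsection{Minimum Load and Symmetric Norms}

\begin{proof}[Proof of Theorem~\ref{thm:load}]
Take $\chi=0$ and $\varphi(r)=r^z$, and let $(O,f^*)$ be optimal. Since $\varphi=\alpha^z\hat\varphi$, part (b) and the dominance property give
\[
\|\load_\varphi(X,f)\|\le\alpha^z\beta\,\|\load_\varphi(O,f^*)\| .
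\]
Minimum-Load $k$-Clustering is the case of $z=1$ and the maximum norm.
\end{proof}

\subsubsection{The Largest Norm of a Cluster}

Here the cost of a cluster is the norm of the vector of distances from its clients to its center, padded with zeros to length $n$.

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
We take $\chi=0$ and use (b) only for the largest load. For the $\ell_z$ norm, $\varphi(r)=r^z$ gives the ratio $\alpha\beta^{1/z}\le\alpha\beta$.

For the other norms, let $w(m)$ be the norm of a vector with $m$ ones, scaled so that $w(1)=1$. If the optimum is zero, the choice $\varphi(r)=r$ finds an optimal solution. Otherwise the optimum lies between $r$ and $nr$ for some client--facility distance $r$. So we can guess a number $B$ between the optimum and twice the optimum.

For the top-$\ell$ norm, take $\varphi(r)=\max\{r-B/\ell,0\}$. In an optimal cluster, fewer than $\ell$ distances exceed $B/\ell$, so its $\varphi$-load is at most $B$. We obtain clusters of $\hat\varphi$-load at most $\beta B$. In each of them, the $\ell$ largest distances sum to at most $\alpha(B+\beta B)$.

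For an arbitrary monotone symmetric norm, let $N(r)=\max\{m\in[n]: r\,w(m)\le B\}$ for $0<r\le B$, and let $h=\sum_{m=1}^n1/m$. Take
\[
\varphi(r)=
\begin{cases}
0 & \text{if } r<B/n,\\
1/N(r) & \text{if } B/n\le r\le B,\\
\beta h+1 & \text{if } r>B.
\end{cases}
\]
This function is nondecreasing. The $m$-th largest distance $r$ of an optimal cluster satisfies $r\,w(m)\le B$, so $\varphi(r)\le1/m$. Thus optimal clusters have $\varphi$-load at most $h$, and we obtain clusters of $\hat\varphi$-load at most $\beta h$.

Consider one of these clusters, with all its distances divided by $\alpha$. None of them exceeds $B$, and those below $B/n$ form a vector of norm at most $B$. For $0\le s\le\log_2n$, let $r_s=2^sB/n$, and let $n_s$ be the number of distances in $[r_s,2r_s)$. Then $\sum_sn_s/N(r_s)\le\beta h$. Split the $n_s$ distances into $\lceil n_s/N(r_s)\rceil$ groups of size at most $N(r_s)$. Each group has norm at most $2r_s\,w(N(r_s))\le2B$. By the triangle inequality, the original distance vector has norm at most
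\[
\alpha\bigl(B+2B(\beta h+\log_2n+1)\bigr)=O(B\log n).\qedhere
\]
\end{proof}

\subsection{Constraints on Size, Load and Radius}

\begin{proof}[Proof of Theorem~\ref{thm:constrained}]
Take $\varphi(r)=r^z$ and
\[
\chi(r)=\frac12\Bigl(\frac1U+\frac{r^z}{B}\Bigr)+(\beta+1)\,\ind[r>\rho].
\]
An optimal solution of the constrained problem is feasible for $\chi$. By (a), every output cluster has at most $2\beta U$ clients, cost at most $2\alpha^z\beta B$ and radius at most $\alpha\rho$. By (b) with $\ell=k$, the total cost is at most $\alpha^z\beta$ times the optimum.
\end{proof}

\subsection{Additional Remarks}

\paragraph*{Scope.}
Unlike the schemes of~\cite{BGI25}, Theorem~\ref{thm:main} does not preserve hard capacities. The constant slack in the budgets is what pays for doubling the closing probabilities. Some shrinking of distances is also unavoidable. The budget function $\chi(r)=(\beta+1)\ind[r>\rho]$ encodes $k$-Supplier, which is NP-hard to approximate within any factor below $3$~\cite{HS86}.

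\paragraph*{Open problems.}
Our proof uses that all facilities have the same budget function and that centers are restricted only in number. It does not cover facility-dependent load bounds, matroid constraints, or fairness constraints. It also remains to find a small constant for Minimum-Load $k$-Clustering, and to decide whether the factor $O(\log n)$ in Theorem~\ref{thm:inner} can be made constant.

\begin{thebibliography}{99}
\small

\bibitem{ABB23}
F.~Abbasi, S.~Banerjee, J.~Byrka, P.~Chalermsook, A.~Gadekar, K.~Khodamoradi, D.~Marx, R.~Sharma, and J.~Spoerhase.
Parameterized approximation schemes for clustering with general norm objectives. In \emph{FOCS}, 2023.

\bibitem{ABFJSS18}
S.~Ahmadian, B.~Behsaz, Z.~Friggstad, A.~Jorati, M.~R. Salavatipour, and C.~Swamy.
Approximation algorithms for minimum-load $k$-facility location. \emph{ACM Trans. Algorithms}, 14(2), 2018.

\bibitem{ASS17}
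H.-C. An, M.~Singh, and O.~Svensson.
LP-based algorithms for capacitated facility location. \emph{SIAM J. Comput.}, 46(1), 2017.

\bibitem{AHL06}
E.~M. Arkin, R.~Hassin, and A.~Levin.
Approximations for minimum and min-max vehicle routing problems. \emph{J. Algorithms}, 59(1), 2006.

\bibitem{BFGPS22}
S.~Bandyapadhyay, F.~V. Fomin, P.~A. Golovach, N.~Purohit, and K.~Simonov.
FPT approximation for fair minimum-load clustering. In \emph{IPEC}, 2022.

\bibitem{BKNS12}
N.~Bansal, N.~Korula, V.~Nagarajan, and A.~Srinivasan.
Solving packing integer programs via randomized rounding with alterations. \emph{Theory of Computing}, 8, 2012.

\bibitem{BGI25}
S.~Bhore, A.~Gadekar, and T.~Inamdar.
Clustering under constraints: Efficient parameterized approximation schemes. arXiv preprint, 2025.

\bibitem{BFRS15}
J.~Byrka, K.~Fleszar, B.~Rybicki, and J.~Spoerhase.
Bi-factor approximation algorithms for hard capacitated $k$-median problems. In \emph{SODA}, 2015.

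\bibitem{BRU16}
J.~Byrka, B.~Rybicki, and S.~Uniyal.
An approximation algorithm for uniform capacitated $k$-median problem with $1+\epsilon$ capacity violation. In \emph{IPCO}, 2016.

\bibitem{CS19}
D.~Chakrabarty and C.~Swamy.
Approximation algorithms for minimum norm and ordered optimization problems. In \emph{STOC}, 2019.

\bibitem{CS19b}
D.~Chakrabarty and C.~Swamy.
Simpler and better algorithms for minimum-norm load balancing. In \emph{ESA}, 2019.

\bibitem{CGKLL19}
V.~Cohen-Addad, A.~Gupta, A.~Kumar, E.~Lee, and J.~Li.
Tight FPT approximations for $k$-median and $k$-means. In \emph{ICALP}, 2019.

\bibitem{CL19}
V.~Cohen-Addad and J.~Li.
On the fixed-parameter tractability of capacitated clustering. In \emph{ICALP}, 2019.

\bibitem{DL26}
H.~Dai and S.~Li.
Simpler algorithms for capacitated $k$-median with $(1+\epsilon)$-violations using new inequalities. arXiv:2610.23348, 2026.

\bibitem{DL16}
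H.~G. Demirci and S.~Li.
Constant approximation for capacitated $k$-median with $(1+\epsilon)$-capacity violation. In \emph{ICALP}, 2016.

\bibitem{EGKRS04}
G.~Even, N.~Garg, J.~K\"onemann, R.~Ravi, and A.~Sinha.
Min-max tree covers of graphs. \emph{Oper. Res. Lett.}, 32(4), 2004.

\bibitem{GG20}
B.~Gamlath and V.~Grinberg.
Approximating star cover problems. In \emph{APPROX/RANDOM}, 2020.

\bibitem{GLS88}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HKS25}
M.~G. Herold, E.~Kipouridis, and J.~Spoerhase.
Clustering to minimize cluster-aware norm objectives. In \emph{SODA}, 2025.

\bibitem{HS86}
D.~S. Hochbaum and D.~B. Shmoys.
A unified approach to approximation algorithms for bottleneck problems. \emph{J. ACM}, 33(3), 1986.

\bibitem{Li17}
S.~Li.
On uniform capacitated $k$-median beyond the natural LP relaxation. \emph{ACM Trans. Algorithms}, 13(2), 2017.

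\bibitem{LV92}
J.-H. Lin and J.~S. Vitter.
Approximation algorithms for geometric median problems. \emph{Inform. Process. Lett.}, 44(5), 1992.

\bibitem{OpenAI26}
OpenAI.
The approximation threshold for metric $k$-median. Preprint, September 2026.

\bibitem{ST93}
D.~B. Shmoys and \'E.~Tardos.
An approximation algorithm for the generalized assignment problem. \emph{Math. Program.}, 62, 1993.

\end{thebibliography}

\end{document}
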